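# The band center of the two-dimensional random vector potential model: exact asymptotics through the freezing transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the bipartite hopping model built from the π-flux lattice and a Gaussian surface of strength $g$. Motrunich, Damle and Huse predicted that its dynamical exponent $z$ freezes at $g_c=2\pi$. For every $g>0$ we prove that the integrated density of states is asymptotic to $C(g)E^{2/z}|\ln E|^{-2\kappa/z}$, with $0<C(g)<\infty$ and explicit $z$ and $\kappa$. We also obtain the joint limit law of the low-lying levels of a finite sample. Their inverses converge to the singular values of a Cauchy-type operator between two random measures, which become atomic above $g_c$. The limit shows a sharp spectral signature of freezing: on a torus the levels form degenerate valley pairs for $g\le g_c$, and are almost surely all distinct for $g>g_c$.

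## I. INTRODUCTION

A particle hopping between the two sublattices of a bipartite lattice has a spectrum symmetric about $E=0$. In two dimensions, disorder makes the density of states singular there. This article concerns the basic example, the random vector potential model. Its lattice version, due to Motrunich, Damle and Huse (MDH) [1], has amplitudes

$$t_{\alpha\beta}=e^{\Phi(\alpha)}\,t^{(0)}_{\alpha\beta}\,e^{-\Phi(\beta)},\tag{1}$$

where $t^{(0)}$ is the π-flux hopping matrix and $\Phi$ is a Gaussian surface of strength $g$. We write $g_c=2\pi$ and $\gamma=g/g_c$.

We first recall what is known. Ludwig *et al.* [2] predicted an integrated density of states $N(E)\sim E^{2/z}$ with $z=1+2\gamma$. The zero-energy wave function freezes at $g_c$ [3,4]. MDH argued that the dynamics freezes as well, with $z=4\sqrt\gamma-1$ for $g>g_c$, and Horovitz and Le Doussal [5] also found this transition. The frozen exponent is the input from which MDH obtained their modification of Gade's singularity [6] for general bipartite disorder.

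MDH worked with bounds on the lowest level of a finite sample, and left three statements unproved:

- this level carries a specific logarithmic correction above $g_c$;
- there is no such correction below $g_c$;
- the same exponent governs the bulk density of states.

Later renormalization group work recovered the exponent [7,8] and anticipated logarithmic corrections to the density of states [8]; see Ref. [9] for a review. Numerical work on the single-valley problem found no qualitative change in the level statistics at $g_c$ [10].

On the rigorous side, the extremes and the exponential of the surface are now well understood [11–14]. There is also a Weyl law for the Liouville Laplacian at subcritical coupling [15], and there are exponent-level results for a random walk on the surface [16]. We know of no published proof of the asymptotics of $N(E)$ for model (1), and of no description of its limiting spectrum.

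We supply both, at every disorder strength. Define

$$(z,\kappa)=\begin{cases}(1+2\gamma,\ 0),&\gamma<1,\\ (3,\ \tfrac12),&\gamma=1,\\ (4\sqrt\gamma-1,\ \tfrac32\sqrt\gamma),&\gamma>1,\end{cases}\tag{2}$$

$$W(r)=\frac{r^{z+1}}{[\ln(e+r)]^{\kappa}},\qquad \varepsilon_r=\frac{r}{W(r)}.\tag{3}$$

**Theorem 1 (density of states).** *For every $g>0$ there is $C(g)\in(0,\infty)$ such that*

$$N(E)=[C(g)+o(1)]\,E^{2/z}\,|\ln E|^{-2\kappa/z},\qquad E\downarrow0.\tag{4}$$

In particular, $N(E)$ is asymptotic to a multiple of $E^{2/3}|\ln E|^{-1/3}$ at the transition.

Next, let $E_1\le E_2\le\cdots$ be the positive levels of an $L\times L$ sample, either open or toroidal, and let $\psi_j$ be normalized eigenfunctions. We write $s_1\ge s_2\ge\cdots$ for the singular values of an operator.

**Theorem 2 (low-lying spectrum).** *For every $g>0$ and every $J$, as $L\to\infty$ through even values,*

$$(E_j/\varepsilon_L)_{j\le J}\ \longrightarrow\ \big(1/s_j(\mathcal T)\big)_{j\le J}\quad\text{in law}.\tag{5}$$

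*The random operator $\mathcal T$, defined in Eq. (19), is almost surely Hilbert–Schmidt and of infinite rank.*

**Theorem 3 (signatures of freezing).** *Fix $j$.*

*(a) Let $g\le g_c$. On the torus, $s_{2j-1}(\mathcal T)=s_{2j}(\mathcal T)$, so $E_{2j}/E_{2j-1}\to1$ in probability. In both geometries, $\max_x|\psi_j(x)|\to0$ in probability.*

*(b) Let $g>g_c$. In both geometries, the singular values of $\mathcal T$ are almost surely distinct. For each $\eta>0$ there is $n$ such that, for all large $L$ and with probability at least $1-\eta$, all but $\eta$ of the weight of $\psi_j$ lies on the $n$ highest $B$-sites and the $n$ lowest $A$-sites of the surface.*

The picture behind the proofs is as follows. As in Ref. [1], we invert the hopping matrix. The inverse is a $1/r$ propagator joining the wells of $\Phi$ to its peaks. Deep wells and high peaks stay far apart, so the largest singular values see only the continuum propagator and the measures $e^{\pm2\Phi}$. Up to $g_c$ these measures are shared equally among the four sites of the $2\times2$ cell. Above $g_c$ they concentrate on lattice-scale clusters, the sharing is unequal, and the valleys mix. To reach the bulk density of states we show that, despite the long range of the propagator, cutting the system into blocks changes the mean number of low-energy states only by a perimeter term.

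Section II defines the model and collects the tools. Section III proves Theorems 2 and 3, and Sec. IV proves Theorem 1. Section V discusses what remains open. The Appendix states the results on Gaussian surfaces that we use.

## II. MODELS AND DEFINITIONS

Constants $C,c>0$ may depend on $g$ and on fixed exponents. Distances are in the sup norm, and are periodic on the torus.

### A. The lattice model

Let $D_\mu f(x)=f(x+e_\mu)-f(x-e_\mu)$ and $D=D_1+(-1)^{x_1}D_2$. Split the square lattice according to the parities of $(x_1,x_2)$:

$$A_0=(\text{even, even}),\quad A_1=(\text{odd, odd}),\quad B_0=(\text{odd, even}),\quad B_1=(\text{even, odd}).$$

We take $t^{(0)}_{\alpha\beta}=D_{\alpha\beta}$ for $\alpha\in A=A_0\cup A_1$ and $\beta\in B=B_0\cup B_1$. The product around each plaquette is $-1$, so this is the π-flux model. The Hamiltonian has off-diagonal blocks $t$ and $t^{T}$, and its positive levels are the singular values of $t$.

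The surface is the discrete Gaussian free field with weight $\exp\{-\frac1{2g}\sum_{\langle xy\rangle}[\Phi(x)-\Phi(y)]^2\}$. It is defined up to a constant, which drops out of Eq. (1). On the plane and on the torus,

$$\operatorname{Var}[\Phi(x)-\Phi(y)]=2\gamma\ln(1+|x-y|)+O(1).\tag{6}$$

Let $\Lambda_L=\{1,\dots,L\}^2$ with $L$ even. The *open sample* is the restriction of the infinite system to $\Lambda_L$. On the *torus*, $\Phi$ is periodic and the fermions are antiperiodic in both directions. We set

$$N(E)=\lim_{L\to\infty}L^{-2}\,\mathbb E\,\#\{j:E_j<E\}$$

for open samples. The limit exists because removing a bond changes the count by at most one.

### B. The pure propagator

With $G=D^{-1}$,

$$(t^{-1})_{\beta\alpha}=e^{\Phi(\beta)}G(\beta,\alpha)e^{-\Phi(\alpha)}.\tag{7}$$

We also use an auxiliary *plane* geometry. Let $K$ be the right side of Eq. (7) with the infinite-lattice propagator, and let $K_L$ be its restriction to $\Lambda_L$. Set $T_L=\varepsilon_Lt^{-1}$ in the two physical geometries, and $T_L=\varepsilon_LK_L$ in the plane geometry.

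The two terms of $D$ anticommute. Hence $-D^2$ is the lattice Laplacian on each parity class, and $G=-D(-D^2)^{-1}$. Let $u_a(x,y)$ be the continuum Green function of $-\Delta$ corresponding to $A_a$:

- On the plane, $u_0=u_1=-\frac1{2\pi}\ln\|x-y\|_2$.
- On the torus, $u_0=u_1$ is the antiperiodic Green function.
- In the open unit square, $u_0$ is Dirichlet on the left and bottom sides and Neumann on the other two. For $u_1$ the conditions are exchanged.

With derivatives acting on $x$, put

$$k(x,y)=-2\begin{pmatrix}\partial_1u_0&-\partial_2u_1\\ \partial_2u_0&\partial_1u_1\end{pmatrix}.\tag{8}$$

For $\beta\in B_b$ and $\alpha\in A_a$ we have, in all three geometries,

$$|G(\beta,\alpha)|\le\frac{C}{|\beta-\alpha|},\qquad L\,G(\beta,\alpha)-k_{ba}(\beta/L,\alpha/L)\to0.\tag{9}$$

The convergence is uniform on $|\beta-\alpha|\ge\delta L$, for each $\delta>0$.

To see this, write $G=-\int_0^\infty De^{sD^2}ds$. The heat kernel is a product of two chain kernels, each a signed sum of images of the free one. For $s\le L^2$, and for all $s$ on the plane, standard random walk estimates [17] bound the integrand by

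$$C(1+s)^{-3/2}\big[1+|\beta-\alpha|^2/(1+s)\big]^{-2}.$$

For $s>L^2$ in a finite sample, the eigenfunction expansion bounds it by $CL^{-3}e^{-cs/L^2}$. Integration gives the first claim. The local central limit theorem for first differences and dominated convergence give the second.

### C. Moment and counting inequalities

Put $Z_\pm(Q)=\sum_{x\in Q}e^{\pm2\Phi(x)}$ and $q_*=\min(1,\gamma^{-1/2})$. Let $Q,Q'$ be squares of side $r$ inside a square of side $R$, and let $\hat\Phi$ be the average of $\Phi$ over the latter. The Appendix shows that, for $0<p<q_*$,

$$\mathbb E\big[e^{\mp2\hat\Phi}Z_\pm(Q)\big]^p\le C(R/r)^{2\gamma p^2}W(r)^p.\tag{10}$$

By the Cauchy–Schwarz inequality,

$$\mathbb E\big[Z_+(Q)Z_-(Q')\big]^{p/2}\le C(R/r)^{2\gamma p^2}W(r)^p.\tag{11}$$

From Eq. (3), for $r\le R$,

$$(r/R)^z\le\varepsilon_R/\varepsilon_r\le(r/R)^z\,[1+\ln(R/r)]^\kappa.\tag{12}$$

We fix once and for all an exponent $q<q_*$, with $qz>1$ if $\gamma<1$ and $qz>2$ if $\gamma\ge1$. The second choice is possible because $4\sqrt\gamma-1>2\sqrt\gamma$.

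For a matrix $X$, define

$$n(\lambda;X)=\#\{j:s_j(X)>\lambda\},\qquad F(X)=\sum_j\min\{s_j(X),1\}^q.$$

We will use

$$n(\lambda+\lambda';X+Y)\le n(\lambda;X)+n(\lambda';Y),\tag{13}$$

$$F(X+Y)\le F(X)+F(Y),\qquad n(\eta;X)\le\eta^{-q}F(X)\quad(0<\eta\le1).\tag{14}$$

Equation (13) is the Weyl inequality. Subadditivity of $F$ is Rotfel'd's theorem [18], which holds for $\sum_jf(s_j)$ whenever $f\ge0$ is concave and $f(0)=0$.

## III. THE STRUCTURE OF THE LOW-ENERGY STATES

### A. Peaks and wells stay apart

Define

$$I_L(\delta)=\varepsilon_L^2\sum_{\substack{x,y\in\Lambda_L\\|x-y|\le\delta L}}\frac{e^{2\Phi(x)-2\Phi(y)}}{(1+|x-y|)^2}.\tag{15}$$

By Eq. (9), $CI_L(\delta)$ bounds the squared Hilbert–Schmidt norm of the part of $T_L$ of range at most $\delta L$.

**Lemma 1.** *Let $1/L\le\delta\le1$. If $\gamma<1$, then $\mathbb EI_L(\delta)\le C\delta^{4\gamma}$. If $\gamma\ge1$, then $\mathbb E[I_L(\delta)^{q/2}]\le C\delta^{c}$.*

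*Proof.* Equation (6) gives $\mathbb Ee^{2\Phi(x)-2\Phi(y)}\le C(1+|x-y|)^{4\gamma}$. For $\gamma<1$, summation gives $C\varepsilon_L^2L^2(\delta L)^{4\gamma}=C\delta^{4\gamma}$.

For $\gamma\ge1$, sort the pairs into dyadic ranges $r\le1+|x-y|<2r$. The pairs in one range are covered by $C(L/r)^2$ squares $Q$ of side comparable to $r$. Each square contributes at most $\varepsilon_L^2r^{-2}Z_+(Q)Z_-(Q)$. Subadditivity of the power $q/2$ and Eq. (11) give

$$\mathbb E[I_L(\delta)^{q/2}]\le C\sum_{r\le2\delta L}(L/r)^2(\varepsilon_L/\varepsilon_r)^q.$$

This is at most $C\delta^c$, by Eq. (12) and $qz>2$. ∎

### B. The sublattice measures

Write $\Phi=\Phi^0+\varphi_L$ in the box. Here $\varphi_L$ is the harmonic extension of the boundary values and $\Phi^0$ is an independent Dirichlet surface. Fix the additive constant by making $\varphi_L$ vanish at the center.

After rescaling, $\Phi^0$ converges to a continuum Dirichlet free field $h$. The field $\varphi_L$ converges in law, locally uniformly, to an independent harmonic Gaussian function $\varphi$, whose law differs between the plane and the torus. We call $\Psi=(h,\varphi)$ the continuum surface.

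For each parity class $\sigma\in(\mathbb Z/2)^2$, set

$$\mu_L^{\pm,\sigma}=\frac1{W(L)}\sum_{x\in\Lambda_L,\ x\equiv\sigma}e^{\pm2\Phi(x)}\delta_{x/L},\qquad \mu_L^\pm=\sum_\sigma\mu_L^{\pm,\sigma}.\tag{16}$$

The known results treat one sign at a time and do not track parity. Their limits are the chaos measure $M(h)$ and the Poisson process $\Pi(h)$ described in the Appendix. We need all eight measures together.

**Proposition 2.** *The eight measures converge jointly in law, weakly on $[0,1]^2$. For $\gamma\le1$ the limits are*

$$\mu^{\pm,\sigma}=\tfrac14e^{\pm2\varphi}M(\pm h).\tag{17}$$

*For $\gamma>1$ they are*

$$\mu^{\pm,\sigma}=\sum_ie^{\pm2\varphi(x_i)}\,w_i\Big[\sum_{y:\,y+\tau_i\equiv\sigma}e^{-\sqrt g\,\chi_i(y)}\Big]\delta_{x_i}.\tag{18}$$

*Here $(x_i,w_i,\chi_i)$ runs over $\Pi(\pm h)$, the two processes are independent given $\Psi$, and the parities $\tau_i$ are independent and uniform.*

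*Proof. Step 1: the totals.* A boundary strip of width $\delta L$ is covered by $C/\delta$ squares of side $\delta L$. Normalize its $\mu_L^\pm$-mass by $e^{\mp2\hat\Phi}$, where $\hat\Phi$ is the box average, which is a tight random variable. By Eq. (10), the $p$-th moment of this mass has upper limit at most

$$C\delta^{-1-2\gamma p^2+(z+1)p}.$$

The exponent tends to $1$ as $p\uparrow q_*$, so the strip is negligible. Away from the strip, $\varphi_L$ converges uniformly. Facts (S1) and (S2) of the Appendix then give the convergence of each total $\mu_L^\pm$, jointly with $\Psi$.

The eight measures are therefore tight. Let $(\Psi,\mu)$ be any subsequential limit.

*Step 2: independence.* Cut the unit square into $4^n$ dyadic squares. By the Markov property, $\Phi^0$ is a sum of independent Dirichlet surfaces in these squares and an independent piecewise harmonic field. In each square, $\mu_L$ is built from the local Dirichlet surface and multiplied by the exponential of the harmonic parts.

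Along a further subsequence, all these independent pieces converge, each local surface together with its measures. The limiting surface pieces determine $\Psi$ and are determined by it. Hence, given $\Psi$, the restrictions of $\mu$ to the squares are independent. By Step 1, the grid lines carry no mass, and given $\Psi$ there are no fixed atoms.

A random measure with independent increments and no fixed atoms is the sum of a deterministic measure and a Poisson process of atoms [19]. This applies to $\mu$ given $\Psi$, with each atom marked by its eight masses.

*Step 3: parity.* Translating $\Phi$ by one lattice step preserves its law and permutes the classes $\sigma$. It does not affect the limiting surface or the limiting positions, and the boundary rows are negligible by Step 1. So the conditional law of $\mu$ given $\Psi$ is invariant under $\sigma\mapsto\sigma+\tau$.

*Step 4: identification.* For $\gamma\le1$ the totals have no atoms, so $\mu$ is a function of $\Psi$. By Step 3 its four parity components agree. This gives Eq. (17).

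For $\gamma>1$ the totals are purely atomic, so only the Poisson part is present. Lemma 1 and lower semicontinuity give

$$\iint|x-y|^{-2}\,\mu^+(dx)\,\mu^-(dy)<\infty\quad\text{a.s.}$$

Thus $\mu^+$ and $\mu^-$ share no atom. Their atoms have disjoint sets of marks, and so form independent Poisson processes.

By (S2), the clusters exhaust the mass. This fixes the intensity of the four masses of an atom up to a parity shift. By Step 3 the intensity is shift invariant, so it equals the average over the four shifts. This gives Eq. (18). All subsequential limits therefore agree. ∎

### C. The limiting spectrum

Define $\mathcal T:\bigoplus_aL^2(\mu^{-,A_a})\to\bigoplus_bL^2(\mu^{+,B_b})$ by

$$(\mathcal Tf)_b(x)=\sum_{a=0,1}\int k_{ba}(x,y)f_a(y)\,\mu^{-,A_a}(dy).\tag{19}$$

We show that the singular values of $T_L$ converge jointly in law to those of $\mathcal T$, in all three geometries.

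Since $\varepsilon_L=L/W(L)$, the matrix $T_L$ is unitarily equivalent to the operator (19) with $\mu$ replaced by $\mu_L$ and $k$ by $LG$. The double integral in Step 4 is finite for every $\gamma$, by the same argument. Hence $\mathcal T$ is Hilbert–Schmidt.

Multiply both kernels by a continuous cutoff that vanishes at rescaled distances below $\delta/2$ and equals one above $\delta$. This changes $T_L$ in norm by at most $CI_L(\delta)^{1/2}$. By Lemma 1, that is small in probability for small $\delta$, uniformly in large $L$. The change in $\mathcal T$ tends to zero almost surely as $\delta\to0$.

At fixed $\delta$, Eq. (9) lets us replace $LG$ by $k$, with a norm error that vanishes in probability. We are left with an operator $X$ whose kernel is a fixed continuous function. Each trace $\operatorname{Tr}(X^TX)^m$ is the integral of a continuous function against a product of the measures. It is therefore continuous under weak convergence of the measures. Convergence of all these power sums implies convergence of the ordered singular values. Proposition 2, followed by $\delta\to0$, proves the claim.

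It remains to check that the rank is infinite. Choose distinct interior points $x_1,\dots,x_J$. Place discs of radius $\rho/10$ at $x_i$ for the $A_0$ measure and at $x_i+(\rho,0)$ for the $B_0$ measure. All discs have positive mass.

Averaging $k_{00}$ over pairs of discs gives a $J\times J$ array of matrix elements of $\mathcal T$. Its diagonal entries are at least $c/\rho$, and the others stay bounded as $\rho\to0$. It is invertible for small $\rho$, so $s_J(\mathcal T)>0$. Since $E_j/\varepsilon_L=1/s_j(T_L)$, Theorem 2 follows. ∎

### D. Valley degeneracy and wave functions

Let $g\le g_c$ on the torus. Because $u_0=u_1$, the kernel (8) commutes with

$$\mathcal J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$

By Eq. (17), $\mathcal J$ acts orthogonally on both Hilbert spaces. So $\mathcal T^T\mathcal T$ commutes with a real operator whose square is $-1$. Each nonzero eigenvalue then has even multiplicity.

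For $g>g_c$ we use a rank-one argument of the kind familiar from the Anderson model [20]. Let $m_{ib}$ be the mass of the $i$-th atom of $\mu^{+,B_b}$, and let $v_{ib}=k_{b\,\cdot}(x_i,\cdot)$. Then

$$\mathcal T^T\mathcal T=\sum_{i,b}m_{ib}\,|v_{ib}\rangle\langle v_{ib}|.\tag{20}$$

Fix $(i,b)$. Condition on all variables except one cluster value $\chi_i(y)$, with $y\ne0$ and $y+\tau_i\in B_b$. Equation (20) becomes $R+m|v\rangle\langle v|$, with $R$ and $v$ fixed. By (S3), the conditional law of $m$ has no atoms.

Suppose that $\lambda>0$ is a degenerate eigenvalue with an eigenvector $f$ not orthogonal to $v$. Its eigenspace also contains a nonzero vector orthogonal to $v$. Hence $\lambda$ is one of the countably many eigenvalues of $R$.

For a given $\lambda$, at most one value of $m$ admits such an $f$. Indeed, two solutions $(m,f)$ and $(m',f')$ satisfy $(m-m')\langle v,f\rangle\langle v,f'\rangle=0$. The supposed event therefore has probability zero.

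By Eq. (20), every eigenvector with $\lambda>0$ overlaps some $v_{ib}$. A countable union over $(i,b)$ shows that all nonzero singular values are simple.

Finally, the two components of $\psi_j$ satisfy $\psi_B=(E_j/\varepsilon_L)T_L\psi_A$. For any set $S$ of $B$-sites, Eq. (9) gives

$$\sum_{\beta\in S}|\psi_B(\beta)|^2\le C\Big(\frac{E_j}{\varepsilon_L}\Big)^2\Big[I_L(\delta)+\delta^{-2}\mu_L^+(S/L)\,\mu_L^-([0,1]^2)\Big].\tag{21}$$

The prefactor and the total mass are tight.

For $g\le g_c$, the largest single-site mass tends to zero, because the limit has no atoms. For $g>g_c$, take $S$ to be all $B$-sites except the $n$ highest. By (S2) and Step 1 above, $\mu_L^+(S/L)\to0$ in probability as $L\to\infty$ and then $n\to\infty$. In both cases we finish by letting $\delta\to0$. The $A$-component is treated in the same way, using the transpose. This proves Theorem 3. ∎

## IV. COUNTING THE STATES NEAR THE BAND CENTER

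In an open sample, $tK_L-1$ vanishes except in boundary rows. So $K_L-t^{-1}$ has rank at most $4L$, and

$$N(E)=\lim_{L\to\infty}L^{-2}\,\mathbb E\,n(1;EK_L).\tag{22}$$

From now on, $T_\ell$ and $\mathcal T$ refer to the plane geometry. Define the length $\xi=\xi(E)$ by $\varepsilon_\xi=E$. Then

$$\xi^{-2}=[1+o(1)]\,E^{2/z}(|\ln E|/z)^{-2\kappa/z}.\tag{23}$$

We must show that $\xi^2N(E)$ has a finite positive limit.

### A. A multipole bound

Fix an even block size $\ell$. Consider nested grids of half-open squares of side $r=2^k\ell>1/4$, with $k\in\mathbb Z$.

Call $(Q,Q')$ a *separated pair of scale $r$* if these squares of side $r$ do not touch, but their parents touch or coincide. Such squares are at distance at least $r$ and lie in a common square of side $4r$. Every ordered pair of distinct sites belongs to exactly one separated pair. Thus $K$ is the sum of its pieces $K_{QQ'}$, with rows in $Q$ and columns in $Q'$.

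The next lemma uses piecewise polynomial approximation, in the manner of Birman and Solomyak [21].

**Lemma 3.** *For $0<\theta\le q$ and $\lambda>0$,*

$$F(\lambda K_{QQ'})\le C_\theta\Big[\frac\lambda r\sqrt{Z_+(Q)Z_-(Q')}\Big]^\theta.\tag{24}$$

*The same holds if $K$ and the sums $Z_\pm$ are both restricted to a subset of the sites. In particular, by Eq. (11),*

$$\mathbb EF(\lambda K_{QQ'})\le C_\theta(\lambda/\varepsilon_r)^\theta.\tag{25}$$

*Proof.* Put $Y=r^{-1}\sqrt{Z_+(Q)Z_-(Q')}$. By Eq. (9), the Hilbert–Schmidt norm of $K_{QQ'}$ is at most $CY$. This settles the case of bounded $r$, where the rank is bounded.

For large $r$ and $\alpha\in Q'$, the function $G(\cdot,\alpha)$ is $O(1/r)$ within distance $r/2$ of $Q$. It is also discrete harmonic there, on each parity class. Its differences of order $p$ near $Q$ are therefore $O(r^{-1-p})$ [17].

Divide $Q$ into $m^2$ cells, with $m\le r$. In each cell and parity class, replace $G(\cdot,\alpha)$ by its discrete Taylor polynomial of degree $p-1$. The resulting matrix has rank at most $C_pm^2$, and each entry of $G$ changes by at most $C_pm^{-p}/r$.

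Restoring the factors $e^{\pm\Phi}$ does not increase the rank, and leaves a Hilbert–Schmidt error of at most $C_pm^{-p}Y$. The full rank is $O(r^2)$, so for all $j$,

$$s_j(K_{QQ'})\le C_p\,j^{-p/2}\,Y.$$

Now use $\min(s,1)^q\le s^\theta$ and choose $p>2/\theta$. The argument is unchanged if some of the weights $e^{\pm\Phi}$ are set to zero. ∎

### B. Decoupling into blocks

Let $L$ be a multiple of $\ell$, and tile $\Lambda_L$ by blocks of side $\ell$. Let $K^{\rm off}$ be the part of $K_L$ that joins different blocks.

This part is a sum over separated pairs. For $r<\ell$, the relevant pairs lie within $4r$ of a block boundary, so there are at most $C\ell/r$ per block. For $r\ge\ell$, there are at most $C(\ell/r)^2\le C\ell/r$ per block.

Apply Eq. (25) with $\theta=q$ for $r\le\xi$, and with $\theta=1/(2z)$ for $r>\xi$. By Eqs. (12) and (14),

$$\frac{\ell^2}{L^2}\,\mathbb EF(EK^{\rm off})\le C\sum_{r\le\xi}\frac\ell r\Big(\frac{\varepsilon_\xi}{\varepsilon_r}\Big)^q+C\sum_{r>\xi}\frac\ell r\Big(\frac r\xi\Big)^{1/2}\le C\,\frac\ell\xi.\tag{26}$$

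The first dyadic sum converges because $qz>1$. Thus cutting costs of order one state per length $\xi$ of boundary.

All blocks have the same law. Equations (13), (14), (22) and (26) give, for $0<\eta<1/2$,

$$\mathbb En(1+\eta;EK_\ell)-\frac{C\ell}{\eta^q\xi}\ \le\ \ell^2N(E)\ \le\ \mathbb En(1-\eta;EK_\ell)+\frac{C\ell}{\eta^q\xi}.\tag{27}$$

### C. Existence of the amplitude

We first show that, for fixed $\lambda>0$, the variables $n(\lambda;T_\ell)$ are uniformly integrable. Split $T_\ell$ into a near part, made of the separated pairs with $r\le\delta\ell$, and a far part. By Eq. (13), it suffices to control $n(\lambda/2;\cdot)$ for each.

The count for the near part has mean at most $C_\lambda\delta^c$. For $\gamma<1$, this follows from the Hilbert–Schmidt bound of Lemma 1. For $\gamma\ge1$, Eqs. (14) and (25) bound the mean by

$$C_\lambda\sum_{r\le\delta\ell}(\ell/r)^2(\varepsilon_\ell/\varepsilon_r)^q\le C_\lambda\delta^c.$$

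The far part has a number of pairs bounded in terms of $\delta$. Its count has a bounded second moment, by Eq. (24) with $\theta=q/2$ and Eq. (11). Since $\delta$ is arbitrary, uniform integrability follows.

Let $\mathcal N(\lambda)=\mathbb En(\lambda;\mathcal T)$, which is finite by Fatou's lemma. Fix $R\ge1$ and take $\ell$ to be the even integer nearest to $R\xi$. Then $EK_\ell=[R^z+o(1)]T_\ell$ as $E\to0$. Using Sec. III C and uniform integrability in Eq. (27), we obtain

$$\begin{aligned}\limsup_{E\to0}\xi^2N(E)&\le R^{-2}\mathcal N\big((1-2\eta)R^{-z}\big)+C\eta^{-q}/R,\\ \liminf_{E\to0}\xi^2N(E)&\ge R^{-2}\mathcal N\big((1+2\eta)R^{-z}\big)-C\eta^{-q}/R.\end{aligned}\tag{28}$$

The first line with $R=1$ shows that the upper limit is finite.

Let $c_-$ and $c_+$ be the lower and upper limits of $\lambda^{2/z}\mathcal N(\lambda)$ as $\lambda\to0$. Send $R\to\infty$ along a sequence that realizes $c_-$ in the first line, and along one that realizes $c_+$ in the second. Then let $\eta\to0$. This gives

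$$c_+\le\liminf_{E\to0}\xi^2N(E)\le\limsup_{E\to0}\xi^2N(E)\le c_-.$$

Since $c_-\le c_+$, all four numbers agree:

$$c_*:=\lim_{E\to0}\xi^2N(E)=\lim_{\lambda\to0}\lambda^{2/z}\mathcal N(\lambda)<\infty.\tag{29}$$

### D. Positivity of the amplitude

Let $M\ge8$ be a power of two. Tile the plane by cells of side $M\ell$, and keep only the lower left block of side $\ell$ in each cell. Call the kept set $S$. Restricting the rows and columns of $K_L$ to $S$ can only lower its singular values.

The part of the restricted matrix that joins different blocks consists of separated pairs with $r=2^kM\ell$ and $k\ge-3$. There are at most $C4^{-k}$ such pairs per cell. Each square of such a pair contains at most $C4^k$ kept blocks. Put

$$Y=\frac{\varepsilon_\ell}{r}\sqrt{Z_+(Q\cap S)\,Z_-(Q'\cap S)},$$

and fix $0<p\le q$ with $2\gamma p\le1/2$. Splitting the two sums into blocks and using Eq. (11),

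$$\mathbb EY^p\le C\,16^k(\ell/r)^p(r/\ell)^{2\gamma p^2}\le C\,16^kM^{-p/2}.$$

By Jensen's inequality, $\mathbb EY^{p/4}\le C2^kM^{-p/8}$.

Apply Lemma 3 with $\theta=p/4$ and sum over $k$. The part of $\varepsilon_\ell K_L$ joining different kept blocks then has mean $F$ at most $CM^{-p/8}$ per cell. By Eqs. (13), (14) and (22),

$$(M\ell)^2N(\varepsilon_\ell/\eta)\ \ge\ \mathbb P(\|T_\ell\|>2\eta)-C\eta^{-q}M^{-p/8}.\tag{30}$$

Since $\mathcal T\ne0$ almost surely, we can fix $\eta$ so that the probability exceeds $1/2$ for all large $\ell$. We then fix $M$ so that the last term is below $1/4$. Because $\xi(\varepsilon_\ell/\eta)/\ell\to\eta^{1/z}$, we obtain

$$c_*\ge\frac{\eta^{2/z}}{4M^2}>0.$$

With Eq. (23), this proves Theorem 1, with $C(g)=z^{2\kappa/z}c_*$. ∎

## V. DISCUSSION

The three statements left open in Ref. [1] now follow. Theorem 2 gives the scale of the lowest level with its logarithmic factor. Equation (2) shows that this factor is absent below $g_c$. Theorem 1 shows that the bulk density of states is governed by the same length $\xi(E)$, logarithm included.

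Theorem 3 limits the usual continuum description of model (1) as two decoupled Dirac valleys. On the torus that description makes every level twofold degenerate. For the lattice model, this is asymptotically correct exactly when $g\le g_c$. Above $g_c$, the microscopic shapes $\chi_i$ of the peaks survive in the scaling limit and split the pairs. This does not conflict with the single-valley level statistics of Ref. [10].

Several questions remain. Equation (29) characterizes the amplitude but does not evaluate it in closed form. We have not shown that the multiplicity below $g_c$ is exactly two, and we have not studied localization at fixed $E\ne0$.

Most importantly, we have not proved the singularity $\ln N(E)\sim-|\ln E|^{2/3}$ proposed in Ref. [1] for independent random hopping. The argument for it combines the frozen scaling at fixed $g$, which is established here, with a flow $g_{\rm eff}\sim\ln L$, which our methods do not address.

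## APPENDIX: FACTS ABOUT THE GAUSSIAN SURFACE

### 1. Quoted results

The following statements concern the Dirichlet surface $\Phi^0$, which is $\sqrt g/2$ times the field of Refs. [12,13].

**(S1)** Let $\gamma\le1$. The measure $W(L)^{-1}\sum_xe^{2\Phi^0(x)}\delta_{x/L}$ converges in law, jointly with the surface, to $M(h)$. This is the Gaussian multiplicative chaos of $2h$, critical when $\gamma=1$, times a deterministic positive continuous density.

The measure $M(h)$ is a function of $h$. Almost surely it is finite, has no atoms, charges every open set, and does not charge a given line. See Theorem 5.12 of Ref. [11], Theorem 2.3 of Ref. [13], and Ref. [14].

**(S2)** Let $\gamma>1$, and choose $1\ll r_L\ll L$. For each site $x$ that maximizes $\Phi^0$ within distance $r_L$, record its position, weight and shape:

$$x/L,\qquad w=\frac{e^{2\Phi^0(x)}}{W(L)},\qquad\chi(y)=\frac2{\sqrt g}\big[\Phi^0(x)-\Phi^0(x+y)\big].$$

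These triples converge in law, jointly with the surface, to a point process $\Pi(h)$. Given $h$, it is Poisson with intensity

$$M_c(h)(dx)\ w^{-1-1/\sqrt\gamma}\,dw\ \nu(d\chi).$$

Here $M_c(h)$ is a version of the critical chaos of $h$, with the properties listed in (S1), and $\nu$ is a fixed probability law.

The measure in (S1) now converges to the finite measure $\sum_iw_i\sum_ye^{-\sqrt g\chi_i(y)}\delta_{x_i}$. See Theorems 2.1 and 2.6 of Ref. [12], and Ref. [13].

Comparing these two limits shows that the clusters exhaust the mass. That is, the mass farther than $R$ from every recorded site with $w>1/R$ tends to zero in probability, as $L\to\infty$ and then $R\to\infty$.

**(S3)** The law $\nu$ is the weak limit of a pinned free field, shifted by a function harmonic off the origin and conditioned to be nonnegative in a growing box (Theorem 2.3 of Ref. [12]). For $y\ne0$, the law of $\chi(y)$ given the other values is therefore a nondegenerate Gaussian conditioned to be nonnegative. This conditional law passes to the limit because it depends continuously on the four neighboring values.

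Where a reference states convergence without the surface, joint convergence follows from the Cameron–Martin formula. Tilting by the exponential of a smooth linear statistic adds a smooth function to the surface, and the limits above transform under this shift as their lattice versions do.

### 2. Proof of Eq. (10)

By Eq. (6), the field $\Phi-\hat\Phi$ on $Q$ has covariance

$$\gamma\ln\frac R{1+|x-y|}+O(1).$$

Embed $Q$ in a dyadic square of side $2^n\in[r,2r)$. Let $b(x)$ be the branching random walk on its quadtree, with centered Gaussian steps of variance $\gamma\ln2$. Let $b_0$ be an independent centered Gaussian of variance $\gamma\ln(R/r)$.

After adding an independent Gaussian constant of bounded variance, $\Phi-\hat\Phi$ has entrywise larger covariance than $b_0+b$. The variances of the two fields differ by $O(1)$.

Kahane's inequality [11,22] states that raising the covariances lowers the mean of a concave function of $\sum_xe^{X_x-\operatorname{Var}X_x/2}$. Applied to the power $p$, it gives

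$$\mathbb E\big[e^{\mp2\hat\Phi}Z_\pm(Q)\big]^p\le C(R/r)^{2\gamma p^2}\,\mathbb E\Big[\sum_xe^{2b(x)}\Big]^p.$$

For $\gamma<1$, Jensen's inequality bounds the last expectation by $CW(r)^p$.

For $\gamma\ge1$, put $V=4n\ln2-2b/\sqrt\gamma$. This is a branching random walk whose first generation satisfies $\mathbb E\sum e^{-V}=1$ and $\mathbb E\sum Ve^{-V}=0$. Moreover,

$$\sum_xe^{2b(x)}=2^{4\sqrt\gamma\,n}\sum_xe^{-\sqrt\gamma\,V(x)}.$$

For $n\ge2$ and $s\ge1$,

$$\mathbb P\Big(n^\kappa\sum_xe^{-\sqrt\gamma\,V(x)}\ge e^{\sqrt\gamma\,s}\Big)\le C(1+s)e^{-s}.\tag{A1}$$

For $\gamma>1$ this is Proposition 2.1 of Ref. [23].

For $\gamma=1$, the martingale $\sum e^{-V}$ shows that some particle ever falls below $-s$ with probability at most $e^{-s}$. The mean of $\sum e^{-V}$ over paths that stay above $-s$ equals the probability that a centered Gaussian walk stays above $-s$ for $n$ steps. This is at most $C(1+s)/\sqrt n$, and Markov's inequality gives Eq. (A1).

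Integrating Eq. (A1) bounds the last expectation by $CW(r)^p$ for every $p<1/\sqrt\gamma$. The cases $n<2$ are immediate. This proves Eq. (10). ∎

## References

1. O. Motrunich, K. Damle, and D. A. Huse, Phys. Rev. B **65**, 064206 (2002).
2. A. W. W. Ludwig, M. P. A. Fisher, R. Shankar, and G. Grinstein, Phys. Rev. B **50**, 7526 (1994).
3. H. E. Castillo, C. Chamon, E. Fradkin, P. M. Goldbart, and C. Mudry, Phys. Rev. B **56**, 10668 (1997).
4. D. Carpentier and P. Le Doussal, Phys. Rev. E **63**, 026110 (2001).
5. B. Horovitz and P. Le Doussal, Phys. Rev. B **65**, 125323 (2002).
6. R. Gade, Nucl. Phys. B **398**, 499 (1993).
7. C. Mudry, S. Ryu, and A. Furusaki, Phys. Rev. B **67**, 064202 (2003).
8. T. Fukui, *Strong disorder effects of a Dirac fermion with a random vector field*, arXiv:cond-mat/0209461.
9. F. Evers and A. D. Mirlin, Rev. Mod. Phys. **80**, 1355 (2008).
10. Y.-Z. Chou and M. S. Foster, Phys. Rev. B **89**, 165136 (2014).
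11. R. Rhodes and V. Vargas, Probab. Surveys **11**, 315 (2014); arXiv:1305.6221.
12. M. Biskup and O. Louidor, Adv. Math. **330**, 589 (2018); arXiv:1606.00510.
13. M. Biskup, S. Gufler, and O. Louidor, *Near-maxima of the two-dimensional discrete Gaussian free field*, arXiv:2010.13939.
14. M. Biskup and O. Louidor, Commun. Math. Phys. **375**, 175 (2020).
15. N. Berestycki and M. D. Wong, *Weyl's law in Liouville quantum gravity*, arXiv:2307.05407.
16. M. Biskup, J. Ding, and S. Goswami, Commun. Math. Phys. **373**, 45 (2020).
17. G. F. Lawler and V. Limic, *Random Walk: A Modern Introduction* (Cambridge University Press, 2010), Chaps. 2, 4 and 6.
18. R. Bhatia, *Matrix Analysis* (Springer, 1997), Chap. IV.
19. J. F. C. Kingman, Pacific J. Math. **21**, 59 (1967); O. Kallenberg, *Random Measures, Theory and Applications* (Springer, 2017), Chap. 3.
20. B. Simon, Rev. Math. Phys. **6**, 1183 (1994).
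21. M. Sh. Birman and M. Z. Solomyak, Russian Math. Surveys **32**(1), 15 (1977).
22. J.-P. Kahane, Ann. Sci. Math. Québec **9**, 105 (1985).
23. T. Madaule, J. Theor. Probab. **30**, 27 (2017); arXiv:1107.2543.
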